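\documentclass[twoside]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
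\newcommand{\cP}{\mathscr P}\newcommand{\fc}{\mathfrak c}\newcommand{\fx}{\mathfrak x}
\newcommand{\sE}{\mathsf E}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\Mat}{Mat}

\title{Non-vanishing of almost all central $L$-values for $U_{n+1}\times U_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\geq 2$. We study the central values $L(1/2,\pi\times\sigma^\vee)$ for definite unitary groups $U_{n+1}\times U_n$ in weights $(k,0,\dots,0)$ and $(j,0,\dots,0)$, where $\pi$ is a sufficiently ramified principal series at one split prime. For every $\sigma$ outside a set of density zero, we prove that the proportion of $\pi$ of weight $k$ with vanishing central value is $O(1/k)$. This establishes the minimalist conjecture for families of $L$-functions of arbitrarily large degree. The proof interpolates the Gan--Gross--Prasad period $p$-adically, with the slopes among the variables, and shows that the period cannot vanish on a product of two families of positive density.
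\end{abstract}

\tableofcontents

\section{Introduction}

The Bloch--Kato conjecture attaches a Selmer class to every central zero of a motivic $L$-function, and such zeros are believed to be rare unless the functional equation forces them. The minimalist conjecture makes this precise: in a natural family with root number $+1$, the central value should be non-zero for a subset of density one (see \cite{KS,SST}). The standard approach, through mollified moments, gives a positive proportion for many families of small degree \cite{IS}, but it falls short of density one even for $\GL_2$.

In this paper we prove the conjecture, with a power saving, for families of Rankin--Selberg $L$-functions of $\GL_{n+1}\times\GL_n$ in the weight aspect, for every $n\geq2$.

To state the result, let $E$ be an imaginary quadratic field, $V$ a positive definite Hermitian space of dimension $n+1$ over $E$, and $W$ the orthogonal complement of a unit vector $e$. Put $G=U(V)$ and $H=U(W)$. Fix a split prime $p>n+1$ and a positive integer $\fc$, prime to $p$, all of whose prime factors split. Fix also $r\geq2$ and characters $\varepsilon_0,\dots,\varepsilon_n$ of $(1+p^r\Z_p)/(1+p^{2r}\Z_p)$ whose restrictions to $1+p^{2r-1}\Z_p$ are distinct. We consider two families of automorphic representations, both spherical away from $p\fc$ and of conductor dividing $\fc$ at the primes dividing $\fc$ (see Definition \ref{families}):
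\begin{itemize}
\item $\cF_k$ consists of the $\pi$ on $G$ of weight $(k,0,\dots,0)$ such that $\pi_p$ is induced from characters extending $\varepsilon_0,\dots,\varepsilon_n$;
\item $\cG$ consists of the $\sigma$ on $H$ with generic parameter, unramified at $p$, of weight $(j,0,\dots,0)$ for some $j\geq0$. We write $\cG_{\leq X}$ for the subset with $j\leq X$.
\end{itemize}
Their sizes are $\#\cF_k\asymp k^n$ and $\#\cG_{\leq X}\asymp X^n$. Let $L(s,\pi\times\sigma^\vee)$ be the completed Rankin--Selberg $L$-function of the base changes to $E$. It has degree $2n(n+1)$ over $\Q$. Our first main result is the following (Theorem \ref{final}).

\begin{main}\label{A}
There is a subset $\cG^{\mathrm{exc}}\subset\cG$ with $\#(\cG^{\mathrm{exc}}\cap\cG_{\leq X})=o(X^n)$ such that, for every $\sigma\in\cG\setminus\cG^{\mathrm{exc}}$,
$$\#\{\pi\in\cF_k: L(1/2,\pi\times\sigma^\vee)=0\}\ll_\sigma k^{n-1}\qquad(k\to\infty).$$
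\end{main}

No average over $k$ is taken, and there is no hypothesis on slopes, residual representations or class numbers. The theorem also gives simultaneous non-vanishing, for almost all $\pi$, against any finite set of non-exceptional $\sigma$. We do not show that $\cG^{\mathrm{exc}}$ is empty, and the ramification at $p$ is essential to our method.

Density one statements are known for twists of a fixed representation by characters of $p$-power conductor \cite{Roh,CV,Jan}. Jin \cite{Jin} has recently shown that no level one eigenform of weight divisible by four has vanishing central value. For $\GL_{n+1}\times\GL_n$ with one factor varying, the existence of a non-zero central value goes back to Zhang \cite{Zha}. Moments and quantitative non-vanishing are studied by Nelson--Venkatesh \cite{NV}, Jana--Nunes \cite{JN}, Yang \cite{Yan} and, for $n=2$, Michel--Ramakrishnan--Yang \cite{MRY}. These works do not reach a positive proportion of the family.

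The proof has a $p$-adic half and an archimedean half. A form of weight $k$ on $G$ is a tuple of homogeneous polynomials of degree $k$ in $x_0,\dots,x_n$. In Section \ref{interp} we show that an eigenform is $p$-adically concentrated near one monomial $x^N$, whose exponents are its slopes up to a bounded error. The eigenvalue equations depend analytically on $N$. So does the branching law from $G$ to $H$, which is read off from
$$x^N(e+w)=\prod_i\bigl(1+x_i(w)\bigr)^{N_i}\qquad(w\in W).$$
Hence the eigenforms of all weights and slopes lie on one affinoid, on which the period against a fixed $\sigma$ is an analytic function. In Section \ref{zo} we deduce a zero--one law. Either the period vanishes for only $O(k^{n-1})$ eigenforms, or it vanishes on the whole of one of finitely many families of positive density. These families do not depend on $\sigma$.

Our second main result (Theorem \ref{product}) shows that the second alternative is rare. Let $M_k$ be the space of algebraic modular forms on $G$ of weight $k$, and $M_k'$ the sum of the spaces on $H$ of weights $j\leq k$, with the levels of Section \ref{prelim}. Both have dimension $\asymp k^n$.

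\begin{main}\label{B}
Let $\delta>0$ and let $k$ be large in terms of $\delta$. If $\cA\subset M_k$ and $\cB\subset M_k'$ are stable under the spherical Hecke algebras and have dimension at least $\delta k^n$, then the Gan--Gross--Prasad period is not identically zero on $\cA\times\cB$.
\end{main}

We prove this in Sections \ref{limits} and \ref{periods} by passing to an ultraproduct in $k$. There, the part of the projector onto $\cA$ that the period can see turns out to be a limit of Hecke operators. This reduces the theorem to the positivity of local integrals.

Several of our techniques have precedents. Wan--Xiao--Zhang \cite{WXZ} observed, for quaternion algebras, that a character of large conductor makes $U_p$ nearly diagonal in the monomial basis. Letting the exponents in a branching law vary $p$-adically is the method by which $p$-adic $L$-functions are built in \cite{GS,BDGJW} and, for the present pair of groups, in \cite{Dim}. Our test vectors are $p$-adic versions of the microlocalised vectors of \cite{NV}. The arguments of Section \ref{limits} are related to the use of Hecke operators in quantum ergodicity \cite{BL,BLL} and to Pytlik's theorem on radial algebras \cite{Pyt}.

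\section{Preliminaries}\label{prelim}

\subsection{Notation}

We keep the notation of the introduction and view $E$ inside $\C$. Let $Z$ be the centre of $G$, $S$ the set of primes dividing $p\fc$, and $\A^S$ the finite adeles away from $S$. The quotients $[G]=G(\Q)\backslash G(\A_f)$ and $[H]$ carry their invariant probability measures. We fix a field isomorphism $\C\cong\C_p$ and write $\cO$ for the valuation ring of $\C_p$.

For $v\notin S$ we choose special maximal compact subgroups $K_v\subset G_v$ and $K_v'\subset H_v$. For almost all $v$ they are to be the stabilisers of $L\oplus\cO_Ee$ and $L$, for a fixed lattice $L\subset W$. We require that
\begin{itemize}
\item[($\bigstar$)] the spherical Plancherel measures of $(G_v,K_v)$ and $(H_v,K'_v)$ are absolutely continuous with respect to Haar measure on the torus of unitary unramified characters.
\end{itemize}
This is Macdonald's standard case \cite[Chapter V]{Mac}, and it can always be arranged. It holds for hyperspecial subgroups. It can fail only in type $BC$, and then only for one of the two classes of special vertices \cite[Lemma 5.1]{Par}.

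An automorphic representation will mean a summand in a fixed orthogonal decomposition of the automorphic spectrum. It has a base change to $E$, compatible with it at the split primes, which is an isobaric sum of conjugate self-dual discrete representations \cite{Lab,Whi,Mok,KMSW}. The parameter is \emph{generic} if these summands are cuspidal. In that case the components at split primes are generic.

\begin{definition}\label{families}
Let $\cF_k$ be the set of automorphic representations $\pi$ of $G$ such that $\pi_\infty\cong\operatorname{Sym}^kV_\C$, $\pi_v$ is $K_v$-spherical for $v\notin S$, $\pi_v$ is generic of conductor dividing $\fc$ for $v\mid\fc$, and $\pi_p$ is a principal series induced from characters extending $\varepsilon_0,\dots,\varepsilon_n$.

Let $\cG$ be the set of automorphic representations $\sigma$ of $H$ with generic parameter such that $\sigma_\infty\cong\operatorname{Sym}^jW_\C$ for some $j$, $\sigma_v$ is $K_v'$-spherical for $v\notin S$, and $\sigma_v$ has conductor dividing $\fc$ for $v\in S$.
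\end{definition}

Every $\pi\in\cF_k$ has generic parameter. Indeed, a residual summand would put two characters with unramified ratio in the cuspidal support of $\pi_p$. We need one direction of the Gan--Gross--Prasad conjecture.

\begin{theorem}[{\cite[Theorem 1.1.5.1]{BPCZ}}]\label{ggp}
Suppose that $\pi$ and $\sigma$ have generic parameters, and that $\int_{H(\Q)\backslash H(\A)}\phi\,\overline{\phi'}\neq0$ for some $\phi\in\pi$ and $\phi'\in\sigma$. Then $L(1/2,\pi\times\sigma^\vee)\neq0$.
\end{theorem}

\subsection{Test Vectors}

Let $v\in S$. Choose a place of $E$ above $v$; for $v=p$ take the one given by $\C\cong\C_p$. A basis of $W$ at this place, followed by $e$, identifies $G_v$ with $\GL_{n+1}(\Q_v)$. Put $r_p=r$, and $r_v=\operatorname{ord}_v\fc$ for $v\mid\fc$. Let
$$K_v=1+v^{r_v}\Mat_{n+1}(\Z_v),\qquad K_v'=K_v\cap H_v.$$
Let $\psi_v$ be an additive character with kernel $\Z_v$, and write $\varepsilon_i(1+x)=\psi_p(c_ix/p^{2r})$. The $c_i\in\Z_p$ are distinct modulo $p$.

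Let $\xi_v$ be the companion matrix of $\prod_i(X-c_i)$ if $v=p$, and of $X^{n+1}$ otherwise, with ones above the diagonal and the coefficients in the last row. Then $e$ is a cyclic vector for $\xi_v$ modulo $v$, and the upper left $n\times n$ block of $\xi_v$ is a nilpotent Jordan block. Define a character of $K_v$ by
$$\chi_v(1+X)=\psi_v\bigl(v^{-2r_v}\tr(\xi_vX)\bigr).$$
We regard $\chi=\prod_{v\in S}\chi_v$ as a character of $K=\prod_vK_v$ and of $K'=\prod_vK_v'$.

The matrix $\xi_p$ is diagonalisable over $\Z_p$. Let $x_0,\dots,x_n$ be the coordinates in an eigenbasis. Since $e$ is cyclic modulo $p$, we can normalise them by $x_i(e)=1$. In these coordinates, $\chi_p(u)=\prod_i\varepsilon_i(u_{ii})$.

\begin{lemma}\label{test}
\begin{enumerate}
\item[(i)] Every $\pi\in\cF_k$ contains the character $\chi$ of $K$, and every $\sigma\in\cG$ contains the character $\chi$ of $K'$.
\item[(ii)] An irreducible representation of $G_p$ containing $\chi_p$ is a principal series as in Definition \ref{families}, and it contains $\chi_p$ once.
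\item[(iii)] Let $v\in S$ and let $\phi$ be a $\chi_v$-isotypic vector in a unitary representation of $G_v$. If $h\in H_v$ and $h\notin K_v'$, then $h\phi$ is orthogonal to all $\chi_v$-isotypic vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $\pi_p$, take the $\chi_p$-equivariant function supported on $BK_p$, where $B$ is the Borel subgroup in the coordinates $x_i$.

In all other cases we have a generic representation of conductor dividing $v^{r_v}$, and we use the construction of Howe and Rodier \cite{Rod}. After an integral conjugation, the character is $1+X\mapsto\psi_v(v^{-2r_v}\sum X_{i,i+1})$. Conjugating by $\diag(1,v^{2r_v},v^{4r_v},\dots)$ turns it into the character $g\mapsto\psi_v(\sum g_{i,i+1})$ of a group $J$. This group is the product of its upper unipotent part and its lower triangular part, and the latter is congruent to $1$ modulo $v^{r_v}$. The essential Whittaker function is fixed by the lower triangular part and is non-zero at the identity \cite{JPSS}. Its projection onto the character of $J$ therefore has the same non-zero value at the identity.

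(ii) Let $T$ be the diagonal torus. The $\chi_p$-isotypic space is a sum of eigenspaces for the characters of $T(\Z_p)K_p$ extending $\chi_p$. These characters are Roche's types for principal series \cite{Roc}, and each occurs as often as its restriction to $T(\Z_p)$ occurs in the Jacquet module. The $\varepsilon_i$ are distinct, so the principal series is irreducible and exactly one of its exponents extends $(\varepsilon_0,\dots,\varepsilon_n)$.

(iii) Suppose that $h\phi$ is not orthogonal to them. Then $\chi_v(u)=\chi_v(h^{-1}uh)$ on $K_v\cap hK_vh^{-1}$. Writing $R=\Mat_{n+1}(\Z_v)$ and taking dual lattices, we get $h\xi_vh^{-1}-\xi_v\in v^{r_v}(R+hRh^{-1})$. Thus $h\xi'h^{-1}=\xi''$ for some $\xi',\xi''\in\xi_v+v^{r_v}R$. Since $he=e$, it follows that $h(\xi')^ie=(\xi'')^ie$ for $0\leq i\leq n$. These vectors form two bases of $\Z_v^{n+1}$ which agree modulo $v^{r_v}$. Hence $h\in K_v$.
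\end{proof}

\subsection{Hecke Algebra}

Let $\cS_k=\cS_k(V)$ be the space of homogeneous polynomials of degree $k$ on $V_\C$, with the action $\rho_k(g)f=f\circ g^{-1}$ and an invariant inner product. Put $D_k=\dim\cS_k=\binom{k+n}{n}$ and
$$M_k=\{\phi:G(\A_f)\to\cS_k\ :\ \phi(\gamma gu)=\chi(u)\rho_k(\gamma)\phi(g)\text{ for }\gamma\in G(\Q),\ u\in K\}.$$
This is the direct sum of the $\chi$-isotypic subspaces of the $\pi_f$ with $\pi_\infty\cong\operatorname{Sym}^kV_\C$. By weak approximation, choose representatives $Y$ for $[G]/K$ with trivial component at $p$. The groups $G(\Q)\cap gKg^{-1}$ are finite and $K_p$ is torsion-free, so they are trivial. Hence $M_k\cong\cS_k^Y$.

Let $\T$ and $\T'$ be the spherical Hecke algebras of $G(\A^S)$ and $H(\A^S)$. Let $t_i\in G_p$ multiply the coordinate $x_i$ by $p$ and fix the others. Let $e_\chi$ be the projector onto $\chi_p$. Since $[K_p:K_p\cap t_iK_pt_i^{-1}]=p^n$, the double coset operators of $t_i^{\mp1}$ are
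$$U_i^\pm=p^n\,e_\chi\, t_i^{\mp1}e_\chi\qquad(0\leq i\leq n).$$
By Lemma \ref{test}(ii), $M_k$ is the direct sum of the joint eigenspaces of $\T$ and the $U_i^\pm$. We call these simply \emph{eigenspaces}, and write $\alpha_i^\pm$ for the eigenvalue of $U_i^\pm$.

\begin{lemma}\label{UU}
We have $\alpha_i^+\alpha_i^-=p^n$.
\end{lemma}

\begin{proof}
The operator $p^{-2n}U_i^+U_i^-$ is the average over $u\in K_p$ of $\chi(u)^{-1}e_\chi\,t_i^{-1}ut_i\,e_\chi$. The element $t_i^{-1}ut_i$ normalises $K_p$. Its term therefore vanishes unless it commutes with $\xi_p$ modulo $p^r$, that is, unless it lies in $K_p$. This happens for a proportion $p^{-n}$ of the $u$, and each such term equals $e_\chi$.
\end{proof}

\subsection{Branching Laws}

Let $\br_j:\cS_k(V)\to\cS_j(W)$ send $f$ to the part of degree $j$ of $w\mapsto f(e+w)$. These maps give an isomorphism $\cS_k(V)\cong\bigoplus_{j\leq k}\cS_j(W)$ of representations of $H$. On monomials,
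\begin{equation}\label{branch}
\br_j(x^N)=\sum_{m_0+\dots+m_n=j}\ \prod_{i=0}^n\binom{N_i}{m_i}\,x^m|_W ,
\end{equation}
which is a polynomial in $N$.

For a representation $\cS$ of $H(\R)$, define $M(H,\cS)$ in the same way as $M_k$, using $(K',\chi)$. Put
$$M_k'=M(H,\cS_k(V))\cong\bigoplus_{j\leq k}M(H,\cS_j(W)),\qquad \cP(\phi,\phi')=\int_{[H]}\langle\phi(h),\phi'(h)\rangle\,dh$$
for $\phi\in M_k$ and $\phi'\in M_k'$. On the $j$-th summand, $\cP$ is a positive multiple of
$$\cP_j(\phi,\phi')=\int_{[H]}\langle\br_j\phi(h),\phi'(h)\rangle\,dh .$$
Each $\sigma\in\cG$ of weight $j$ cuts out a non-zero $\T'$-stable subspace $M'[\sigma]\subset M(H,\cS_j(W))$. If $\phi$ belongs to $\pi$ and $\phi'\in M'[\sigma]$, then $\cP_j(\phi,\phi')$ is a finite sum of periods as in Theorem \ref{ggp}.

\section{\texorpdfstring{$p$}{p}-adic Interpolation of Eigenforms}\label{interp}

In this section we place the eigenforms of all weights on a single affinoid and interpolate the period on it.

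\subsection{Coefficients of Hecke Operators}

For $N\in\Z^{n+1}$ put $|N|=\sum N_i$ and $\|N\|=\max|N_i|$. Let $\Lambda=\{\nu\in\Z^{n+1}:|\nu|=0\}$. We write $\phi\in M_k$ as $\sum_{|N|=k}\phi_Nx^N$ with $\phi_N\in\C_p^Y$, where $\phi_N=0$ if $N$ has a negative entry. Let $s=(s_0,\dots,s_n)$ be variables.

\begin{lemma}\label{coeff}
Let $T\in\T$ be a double coset operator. There are matrices $T_\nu,U^\pm_{i,\nu}\in\Mat_Y(\cO\langle s\rangle)$ for $\nu\in\Lambda$, independent of $k$ and tending to zero as $\|\nu\|\to\infty$, such that
$$(T\phi)_N=\sum_{\nu}T_\nu(N)\phi_{N+\nu},\qquad (U_i^\pm\phi)_N=p^{\pm N_i}\sum_\nu U^\pm_{i,\nu}(N)\phi_{N+\nu}$$
for $\phi\in M_k$ and $|N|=k$. Moreover, $U^\pm_{i,\nu}(N)=0$ if $N\in\Z^{n+1}$ and $N_i<0\leq N_i+\nu_i$.
\end{lemma}

\begin{proof}
On $\cS_k^Y$, the entries of $T$ are fixed $\cO$-linear combinations of operators $\rho_k(\gamma)$ with $\gamma\in K_p$. For $U_i^\pm$ the same holds with $\gamma\in K_pt_i^{\mp1}K_p$. Because $r\geq2$, this double coset lies in $t_i^{\mp1}(1+p\Mat_{n+1}(\Z_p))$. Also $\rho_k(t_i^{\mp1})x^N=p^{\pm N_i}x^N$. So it is enough to treat $g\in1+p\Mat_{n+1}(\Z_p)$.

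For such $g$ there are $b_{il}\in\Z_p$ with
$$\rho_k(g)x^N=x^N\prod_i\Bigl(1+p\sum_lb_{il}\,x_l/x_i\Bigr)^{N_i}.$$
Since $p$ is odd, the polynomials $p^m\binom{s_i}{m}$ lie in $\Z_p[s_i]$ and tend to zero. The coefficient $g_\nu(s)$ of $x^{-\nu}$ in $\prod_i(1+p\sum_lb_{il}x_l/x_i)^{s_i+\nu_i}$ therefore lies in $\Z_p\langle s\rangle$ and tends to zero with $\nu$. We have $(\rho_k(g)f)_N=\sum_\nu g_\nu(N)f_{N+\nu}$.

If $s=N$ and $N_i+\nu_i\geq0$, every power of $x_i$ in the product is at least $-N_i-\nu_i$. This gives the last assertion.
\end{proof}

\subsection{The Space of Eigenforms}

Let $\Lambda_0=\{\nu\in\Lambda:\|\nu\|\leq n\}$. Introduce variables $u_i^\pm$ for $0\leq i\leq n$, and $w=(w_\nu)_{\nu\in\Lambda_0}$, where each $w_\nu$ is a column indexed by $Y$. For each $\nu\in\Lambda\setminus\Lambda_0$ fix an index $i$ and a sign with $\pm\nu_i=\|\nu\|$. Consider the system
\begin{equation}\label{fix}
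\Phi_\nu=w_\nu\quad(\nu\in\Lambda_0),\qquad
\Phi_\nu=p^{\|\nu\|-n}\,u_i^\mp\sum_{\nu'}U^\pm_{i,\nu'}(s+\nu)\Phi_{\nu+\nu'}\quad(\nu\notin\Lambda_0).
\end{equation}
Its right-hand side is a contraction on bounded sequences. It therefore has a unique bounded solution with entries in $\cO\langle s,u,w\rangle$. This solution is linear in $w$, and $\Phi_\nu\to0$. Uniqueness also holds after evaluation at any point of the unit polydisc.

\begin{definition}
Let $\cX$ be the closed analytic subset of the unit polydisc over $\C_p$, with coordinates $(s,u,w)$, defined by the following conditions:
\begin{enumerate}
\item[(a)] $u_i^+u_i^-=p^n$ for all $i$;
\item[(b)] $u_i^\pm\Phi_\nu=p^{\pm\nu_i}\sum_{\nu'}U^\pm_{i,\nu'}(s+\nu)\Phi_{\nu+\nu'}$ for all $i$, all $\nu$ and both signs;
\item[(c)] for each double coset operator $T\in\T$, all $2\times2$ minors of the pair of vectors $(\Phi_\nu)_\nu$ and $\bigl(\sum_{\nu'}T_{\nu'}(s+\nu)\Phi_{\nu+\nu'}\bigr)_\nu$ vanish.
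\end{enumerate}
For $\fx=(N,u,w)\in\cX$ with $N\in\Z^{n+1}$, put $\phi_\fx=\sum_\nu\Phi_\nu(\fx)x^{N+\nu}$. We call $\fx$ \emph{classical} if in addition $w\neq0$ and $N_i\geq n$ for all $i$.
\end{definition}

\begin{proposition}\label{classical}
\begin{enumerate}
\item[(i)] If $\fx=(N,u,w)$ is classical, then $\phi_\fx$ is a non-zero eigenform in $M_{|N|}$ with $\alpha_i^\pm=p^{\pm N_i}u_i^\pm$.
\item[(ii)] For every eigenspace $\cE\subset M_k$ there are $N\in\Z_{\geq0}^{n+1}$ and $u$ such that each $\phi\in\cE$ with integral coefficients equals $\phi_\fx$ for some $\fx=(N,u,w)\in\cX$. In particular $\dim\cE\leq\#Y\cdot\#\Lambda_0$.
\end{enumerate}
In both cases $N_i\leq v_p(\alpha_i^+)\leq N_i+n$ for all $i$.
\end{proposition}

\begin{proof}
(i) Put $\alpha_i^\pm=p^{\pm N_i}u_i^\pm$. By (b), the coefficients $\phi_M$ of the Laurent series $\phi_\fx$ satisfy
$$\alpha_i^\pm\phi_M=p^{\pm M_i}\sum_\nu U^\pm_{i,\nu}(M)\phi_{M+\nu}.$$
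Fix $i$, and let $C$ be the supremum of the norms of the $\phi_M$ with $M_i<0$. By the last assertion of Lemma \ref{coeff}, the equations with the minus sign give $|\alpha_i^-|_p\,C\leq C/p$. But (a) gives $v_p(\alpha_i^-)\leq n-N_i\leq0$, so $C=0$. Thus $\phi_\fx$ is a polynomial, and (b) and (c) say that it is an eigenform.

(ii) Take a non-zero element of $\cE$, and let $N$ index one of its coefficients of largest norm. Lemma \ref{coeff} shows that $u_i^\pm=p^{\mp N_i}\alpha_i^\pm$ is integral, and Lemma \ref{UU} gives (a). For any $\phi\in\cE$, the sequence $(\phi_{N+\nu})_\nu$ satisfies (b) and (c) at $s=N$. Multiplying (b) by $p^{-n}u_i^\mp$ gives \eqref{fix}. By uniqueness, $\phi_{N+\nu}=\Phi_\nu(N,u,w)$ with $w=(\phi_{N+\nu})_{\nu\in\Lambda_0}$.

The final inequalities follow from (a).
\end{proof}

We fix such an $N$ for each eigenspace, and call the eigenspace \emph{interior} if $N_i\geq n$ for all $i$.

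\begin{lemma}\label{boundary}
The eigenspaces in $M_k$ that are not interior have total dimension $O(k^{n-1})$.
\end{lemma}

\begin{proof}
Such an eigenspace has $v_p(\alpha_i^+)<2n$ for some $i$. The matrix of $U_i^+$ is the product of $\diag(p^{N_i})$ and an integral matrix. Each exponent occurs at most $b=\#Y\,(k+1)^{n-1}$ times. The Newton polygon lies above the Hodge polygon, so the $m$ smallest slopes have sum at least $m^2/2b-m$. If they are all less than $2n$, then $m\leq(4n+2)b$.
\end{proof}

\subsection{The Interpolation Theorem}

\begin{theorem}\label{interpolation}
For every $\phi'\in M(H,\cS_j(W))$ there is an analytic function $\cL_{\phi'}$ on $\cX$ such that $\cL_{\phi'}(\fx)=\cP_j(\phi_\fx,\phi')$ at every classical point $\fx$.
\end{theorem}

\begin{proof}
Choose representatives for $[H]/(K\cap K')$ with trivial component at $p$. Write each one as $\gamma yu$ with $\gamma\in G(\Q)$, $y\in Y$ and $u\in K$, so that $\gamma\in K_p$. Then $\cP_j(\phi,\phi')$ is a finite sum of terms $\lambda\bigl(\br_j\rho_k(\gamma)\phi(y)\bigr)$. Here the linear forms $\lambda$ on $\cS_j(W)$ and the pairs $(\gamma,y)$ do not depend on $k$.

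By \eqref{branch} and the proof of Lemma \ref{coeff}, such a term for $\phi=\phi_\fx$ is the value at $\fx$ of
$$\sum_{\nu,\nu'}B(s+\nu)\,\gamma_{\nu'}(s+\nu)\,\Phi_{\nu+\nu'}(y),$$
where $B$ is the polynomial with $B(N)=\lambda(\br_jx^N)$. The series converges because $\gamma_{\nu'}\to0$ and $\Phi_\nu\to0$.
\end{proof}

\section{A Zero--One Law}\label{zo}

We now count the classical points on subvarieties of $\cX$. We use a theorem of Lipshitz \cite{Lip} (see also \cite{Bar}): \emph{for a morphism of affinoid varieties over $\C_p$, the number of isolated points in a fibre is bounded independently of the fibre.}

\begin{lemma}\label{count}
Let $\cY\subset\cX$ be an irreducible closed subvariety. Let $\Sigma\subset\cY$ be a Zariski dense set of classical points, each isolated in its fibre under $s:\cY\to\C_p^{n+1}$. Then $\dim\cY\leq n+1$, and:
\begin{enumerate}
\item[(i)] if $\dim\cY=n+1$, then $s(\cY)$ contains a coset of $p^a\Z^{n+1}$ in $\Z^{n+1}$, for some $a$;
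\item[(ii)] if $\dim\cY\leq n$, then the number of points of $\Sigma$ with $|s|=k$ is $O(k^{n-1})$ as $k\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=\dim\cY$. Some point of $\Sigma$ lies in the dense open set where $\cY$ is smooth and $ds$ has maximal rank. That point is isolated in its fibre, so the rank is $m$ by the constant rank theorem. Thus $m\leq n+1$, and (i) follows from the inverse function theorem.

We prove (ii) by induction on $m$. There is nothing to prove if $|s|=\sum s_i$ is constant on $\cY$. Otherwise $d|s|\neq0$, and there are $m-1$ coordinates $s_i$ which, together with $|s|$, define a map that is \'etale outside a proper closed subset $\cY'$. On the points of $\Sigma$ with $|s|=k$, these coordinates take at most $(k+1)^{m-1}$ values. By Lipshitz's theorem, $O(k^{m-1})$ of these points lie outside $\cY'$. For the others, apply the inductive hypothesis to the components of the closure of $\Sigma\cap\cY'$.
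\end{proof}

\begin{theorem}\label{zeroone}
There are finitely many sequences $(\cA^{(i)}_k)_k$ of $\T$-stable subspaces $\cA_k^{(i)}\subset M_k$ with the following properties. For each $i$, we have $\dim\cA_k^{(i)}\gg k^n$ for all large $k$ in some arithmetic progression. For each $\sigma\in\cG$, of weight $j$, at least one of the following holds:
\begin{enumerate}
\item[(A)] for some $i$, $\cP_j$ vanishes on $\cA_k^{(i)}\times M'[\sigma]$ for all $k$;
\item[(B)] $\cP_j$ vanishes on $\cE\times M'[\sigma]$ for only $O_\sigma(k^{n-1})$ eigenspaces $\cE\subset M_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Order the coordinates of $w$. An interior eigenspace $\cE$ embeds in $w$-space by Proposition \ref{classical}(ii). Choose a non-zero vector of $\cE$ with the largest possible number $m$ of initial zero coordinates. It is unique up to scalars. Scale it so that a coordinate of $w$ of largest norm, say the $c$-th, equals $1$. We obtain a classical point $\fx_\cE$ of the closed subset $\cX_{m,c}\subset\cX$ on which the first $m$ coordinates of $w$ are $0$ and the $c$-th is $1$.

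This point is isolated in its fibre in $\cX_{m,c}$. Indeed, by Proposition \ref{classical}(i) the fibre is the disjoint union of the finitely many closed subsets $\{\phi_\fx\in\cE'\}$, as $\cE'$ runs over the eigenspaces in $M_k$. The subset with $\cE'=\cE$ is the single point $\fx_\cE$.

For each of the finitely many pairs $(m,c)$, take the Zariski closure of the corresponding points $\fx_\cE$, over all $k$. By Lemma \ref{count}, its components have dimension at most $n+1$. Let $\cY_i$ run over those of dimension $n+1$. Define $\cA_k^{(i)}$ to be the span of the $\phi_\fx$ for classical $\fx\in\cY_i$ with $|s|=k$.

By Lemma \ref{count}(i), for large $k$ in a suitable progression these points have $\gg k^n$ different values of $s$. By the inequalities in Proposition \ref{classical}, one eigenspace accounts for at most $(n+1)^{n+1}$ values. So $\dim\cA_k^{(i)}\gg k^n$.

Suppose that (A) fails for $\sigma$. By Theorem \ref{interpolation}, the common zero locus of the $\cL_{\phi'}$ with $\phi'\in M'[\sigma]$ contains no $\cY_i$. The points $\fx_\cE$ in this locus then have closure of dimension at most $n$. Lemmas \ref{count}(ii) and \ref{boundary} give (B).
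\end{proof}

\section{Large Weight Limits}\label{limits}

In this section we fix a sequence of weights $k\to\infty$ and $\T$-stable subspaces $\cA_k\subset M_k$, and describe the limit of the projectors onto them. Limits in $k$ are taken along a non-principal ultrafilter.

\subsection{The Limit Algebra}

Let $(\cM,\tau)$ be the tracial ultraproduct of the algebras $\End(\cS_k)$, with traces $D_k^{-1}\tr$. Put $\cH=L^2(\cM,\tau)$ and $\rho(g)=(\rho_k(g))_k$. Let $\PP$ be the space of orthogonal projectors of rank one in $V_\C$, with its invariant probability measure. The group $G(\R)$ acts on it by conjugation.

For a Hermitian operator $a$ on $V_\C$, put $\Op_k(a)f=k^{-1}\frac{d}{dt}(f\circ e^{ta})|_{t=0}$. These self-adjoint operators have norm at most $\|a\|$ and commutators $O(1/k)$. So they define commuting elements $\Op(a)\in\cM$.

If $a$ has eigenvalues $a_i$, then $\Op_k(a)$ has eigenvalues $\sum a_iN_i/k$, and the points $N/k$ equidistribute in the simplex. Hence $\Op(a)$ has the same distribution as the function $z\mapsto\tr(az)$ on $\PP$. Since $\Op$ is linear, the joint distribution of the $\Op(a)$ is the invariant measure on $\PP$.

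Let $\sE$ be the joint spectral measure, on $\PP\times\PP$, of left and right multiplication by the $\Op(a)$ on $\cH$. It has the following properties:
\begin{itemize}
\item $\sE(C\times\PP)=\sE(\PP\times C)=0$ for every null set $C$;
\item the map $X\mapsto\rho(g)X\rho(g')^{-1}$ moves supports by $(g,g')$;
\item an element that commutes with $\Op(a)$ is supported on $\{(z,z'):\tr(az)=\tr(az')\}$.
\end{itemize}
In particular, $\rho(g)$ is supported on the graph $\Delta_g=\{(gz,z):z\in\PP\}$. A non-central element has a null set of fixed points, so
\begin{equation}\label{orth}
\sE(\Delta_g)\sE(\Delta_{g'})=0\quad\text{and}\quad\tau(\rho(g^{-1}g'))=0\qquad\text{if }g^{-1}g'\notin Z(\R).
\end{equation}

Let $\phi$ run over an orthonormal basis of $\cA_k$ consisting of $\T$-eigenforms. For $x,x'\in G(\A_f)$ define
$$P(x,x')=\Bigl(\sum_\phi\phi(x)\phi(x')^*\Bigr)_k\in\cM .$$
We have $P(\gamma xu,\gamma'x'u')=\chi(u)\overline{\chi(u')}\rho(\gamma)P(x,x')\rho(\gamma')^{-1}$. The matrix $P=(P(y,y'))\in\Mat_Y(\cM)$ is $\#Y$ times a projection, and it commutes with $\T$.

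\subsection{Hecke Operators at Large Primes}

Let $\ell$ run over the large split primes, each with a chosen place of $E$ above it. Put $t_\ell=\diag(\ell,1,\dots,1)$ and $d_\ell=\diag(\ell,1,\dots,1,\ell^{-1})$. The double cosets $Kt_\ell K$ and $Kd_\ell K$ contain $q=1+\ell+\dots+\ell^n$ and $q(q-1)$ cosets of $K$ respectively.

By strong approximation, an automorphic representation that is one-dimensional at $\ell$ is one-dimensional. Since $n\geq2$, Oh's bound for matrix coefficients \cite[Theorem 1.1]{Oh} gives
\begin{equation}\label{decay}
|\langle t_\ell F,F'\rangle|\ll_n\ell^{-1/2}\|F\|\,\|F'\|
\end{equation}
for $K_\ell$-fixed $F,F'\in L^2(G(\Q)\backslash G(\A))$, provided that $F$ is orthogonal to the one-dimensional representations.

Put $\Gamma_\ell(y,y')=G(\Q)\cap yKt_\ell Ky'^{-1}$, and let $T_\ell=q^{-1/2}[Kt_\ell K]\in\Mat_Y(\cM)$. The $(y,y')$ entry of $T_\ell$ is $q^{-1/2}\sum c_\gamma\rho(\gamma)$, summed over $\gamma\in\Gamma_\ell(y,y')$, with $|c_\gamma|=1$. For $C\subset G(\R)$, let $T_\ell^C$ be obtained by keeping only the terms with $\gamma\in C$.

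\begin{lemma}\label{hecke}
\begin{enumerate}
\item[(i)] For every $C$, the operator norm of $T_\ell^C$ is at most $n+1$.
\item[(ii)] If $C$ is closed, null and stable under $Z(\R)$, then $\|T_\ell^CX\|_2\to0$ as $\ell\to\infty$, for every $X\in\Mat_Y(\cH)$.
\item[(iii)] $T_\ell PT_\ell^*\to P$ weakly in $\Mat_Y(\cH)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{orth}, only central words $\gamma_1\gamma_2^{-1}\cdots\gamma_{2m}^{-1}$ contribute to the trace of $(T_\ell^CT_\ell^{C*})^m$. Such a word lies in $K$ away from $\ell$ and has unit determinant at $\ell$, so it equals $1$. The normalised trace is therefore at most $q^{-m}$ times the number of closed alternating walks of length $2m$ at the origin of $G_\ell/K_\ell$. On $L^2(G_\ell/K_\ell)$, which is tempered, $[K_\ell t_\ell K_\ell]$ has norm at most $(n+1)\ell^{n/2}$. So the trace is at most $(n+1)^{2m}$. Since $\tau$ is faithful, the claim follows on letting $m\to\infty$.

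(ii) We first show that $\#(\Gamma_\ell(y,y')\cap C)=o(q)$, by the argument of \cite{COU}. We have $G(\Q)\backslash G(\A)/K=G(\R)\times Y$. Let $O$ be a compact neighbourhood of $1$ in $G(\R)$. Let $F$ and $F'$ be the indicator functions of $C^{-1}O\times\{y'\}$ and $O\times\{y\}$. Then
$$q^{-1}\#(\Gamma_\ell(y,y')\cap C)\,\|F'\|^2\leq\langle t_\ell F,F'\rangle .$$
As $F$ is $Z(\R)$-invariant, only a fixed finite set of characters occurs in it. By \eqref{decay}, the right side is $O(\vol(C^{-1}O)\vol(O))+O(\ell^{-1/2})$. Let $\ell\to\infty$ and then shrink $O$ to get the count.

As in (i), the elements of $\Gamma_\ell(y,y')$ are distinct modulo $Z$. So \eqref{orth} gives $\|T_\ell^C\|_2\to0$. This proves (ii) for bounded $X$, and (i) extends it to all $X$.

(iii) We have $T_\ell PT_\ell^*=T_\ell T_\ell^*P$ and $T_\ell T_\ell^*=1+q^{-1}[Kd_\ell K]$. The elements $T_\ell T_\ell^*-1$ are bounded by (i) and mutually orthogonal by \eqref{orth}. Hence they tend weakly to zero.
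\end{proof}

\subsection{Support Conditions}

Let $z_e\in\PP$ be the projector onto $e$, and put
$$\Delta_H=\{(z,z')\in\PP\times\PP:\tr(z_ez)=\tr(z_ez')\}.$$
This set contains $\Delta_\gamma$ for every $\gamma\in H(\Q)$.

\begin{proposition}\label{support}
For all $x,x'$ we have $\sE(\Delta_H)P(x,x')=\sum_{\gamma\in H(\Q)}\sE(\Delta_\gamma)P(x,x')$.
\end{proposition}

\begin{proof}
Let $\Herm$ be the $\Q$-vector space of self-adjoint elements of $\End_E(V)$. Define the \emph{type} of $(z,z')$ to be the subspace
$$\cU=\{(a,a')\in\Herm\times\Herm:\tr(az)=\tr(a'z')\}.$$
This gives a countable Borel partition of $\PP\times\PP$, equivariant for $G(\Q)\times G(\Q)$. We write $P=\sum_\cU P_\cU$ accordingly.

The zero set in $\PP$ of a non-zero Hermitian form is null. So we need only consider types that are graphs of isomorphisms between two subspaces $\cU_1,\cU_2\subset\Herm$. Every type contains $(1,1)$, and the types in $\Delta_H$ also contain $(z_e,z_e)$. By Lemma \ref{hecke}(i) and (iii), to prove that $P_\cU=0$ it suffices to show that
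\begin{equation}\label{criterion}
\langle T_\ell P_\cV T_\ell^*,P_\cU\rangle\to0\quad\text{for every type }\cV .
\end{equation}

Suppose first that $\Q\cdot1\subsetneq\cU_1\subsetneq\Herm$. The traceless Hermitian operators form an irreducible representation of $G(\R)$, so the stabiliser of $\cU_1\otimes\R$ is a proper closed subgroup. The set $C$ of $g\in G(\R)$ carrying $\cV_1\otimes\R$ to $\cU_1\otimes\R$ is therefore closed, null and $Z(\R)$-stable. By equivariance, the first factor $T_\ell$ in \eqref{criterion} may be replaced by $T_\ell^C$. Lemma \ref{hecke} now gives $P_\cU=0$.

Suppose next that $\cU$ is the graph of a linear automorphism $\theta$ of $\Herm$, and that $P_\cU\neq0$. The points of type $\cU$ satisfy $z=\theta^*z'$, where $\theta^*$ is the adjoint for the trace form. So $\theta^*$ maps a subset of $\PP$ of positive measure into $\PP$. By analyticity it maps all of $\PP$ into $\PP$, and by Zariski density its complexification preserves the matrices of rank one. A linear bijection with this property has the form $a\mapsto gag'$ or $a\mapsto ga^{t}g'$ \cite{MM}. As $\theta(1)=1$, the map $\theta^*$ preserves the trace, which forces $g'=g^{-1}$. Thus $\theta$ is an automorphism or an anti-automorphism of $\End_E(V)$, and $\theta^*=\theta^{-1}$.

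We rule out anti-automorphisms. In that case a non-zero term in \eqref{criterion} requires $\cV$ to be the graph of an anti-automorphism $\theta'$ with $\theta\circ\Ad\gamma=\Ad\gamma'\circ\theta'$, where $\gamma$ and $\gamma'$ lie in $K_\ell t_\ell K_\ell$ at $\ell$. For large $\ell$, both $\theta$ and $\theta'$ preserve $\Mat_{n+1}(\Z_\ell)$. Then $\gamma'$ and $\gamma^{-1}$ have the same elementary divisors up to a scalar. But $(\ell,1,\dots,1)$ and $(1,\dots,1,\ell^{-1})$ are not proportional when $n\geq2$. So \eqref{criterion} holds, a contradiction.

The types excluded so far form a set stable under $G(\Q)\times G(\Q)$, so no $P(x,x')$ has a component on them. For each remaining type in $\Delta_H$, the map $\theta$ is an automorphism fixing $z_e$. By Skolem--Noether, $\theta^{-1}=\Ad\gamma$ for a similitude $\gamma$ of $V$ that preserves the line $Ee$. After scaling we have $\gamma e=e$, so $\gamma\in H(\Q)$. The points of this type lie on $\Delta_\gamma$. Since $H\cap Z=1$, the result follows from \eqref{orth}.
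\end{proof}

It remains to compute the components on the graphs. Put
$$f(g)=\int_{[G]}\tau(P(x,xg))\,dx=\lim_kD_k^{-1}\sum_\phi\langle\phi,g\phi\rangle\qquad(g\in G(\A_f)).$$

\begin{proposition}\label{radial}
For $\gamma\in G(\Q)$ we have $\sE(\Delta_\gamma)P(x,x')=f(x^{-1}\gamma x')\,\rho(\gamma)$.
\end{proposition}

\begin{proof}
Put $F_g(x)=\sE(\Delta_1)P(x,xg)\in\cH$. By equivariance, it is enough to show that $F_g$ is a constant scalar. We have $F_g(\gamma x)=\rho(\gamma)F_g(x)\rho(\gamma)^{-1}$, and $F_g$ is invariant under an open compact subgroup. Its $L^2$-norm $\|F_g\|$ over $[G]$ depends only on $KgK$.

If $xg\in\gamma yK$, then $F_g(x)$ has the same norm as $\sE(\Delta_\gamma)P(x,y)$. By \eqref{orth},
$$\sum_{g\in G(\A_f)/Z(\Q)K}\|F_g\|^2<\infty .$$
Fix $g$. For large $\ell$ we may assume that $g_\ell=1$. The $q(q-1)$ cosets in $gK_\ell d_\ell K$ are distinct modulo $Z(\Q)$, also as $\ell$ varies. Hence $q\|F_{gd_\ell}\|\to0$.

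Since $P$ commutes with $T_\ell$, we have
$$\sum_{t\in K_\ell t_\ell K_\ell/K_\ell}P(xt,xgt_\ell)=\sum_{t'\in K_\ell t_\ell^{-1}K_\ell/K_\ell}P(x,xgt_\ell t').$$
Apply $\sE(\Delta_1)$. The terms $t=t_\ell$ and $t'=t_\ell^{-1}$ give $F_g(xt_\ell)$ and $F_g(x)$. Each of the other $2(q-1)$ terms has norm $\|F_{gd_\ell}\|$, because $t^{-1}t_\ell$ and $t_\ell t'$ lie in $K_\ell d_\ell K_\ell$. Therefore
\begin{equation}\label{inv}
\|t_\ell F_g-F_g\|\to0\qquad(\ell\to\infty).
\end{equation}

The function $F^0=F_g-\tau(F_g)$ is determined by finitely many values. It is thus the limit of an $L^2$-bounded sequence of algebraic modular forms of fixed level, with values in the traceless part of $\End(\cS_k)$. By Schur's lemma for $SU(V)(\R)$, that representation contains no character. So \eqref{decay} gives $\langle t_\ell F^0,F^0\rangle\to0$, and \eqref{inv} gives $F^0=0$.

The same argument shows that the scalar function $F_g$ is a combination of finitely many characters $\eta\circ\det$ of finite order. By \eqref{inv}, each character that occurs satisfies $\eta(\det t_\ell)=1$ for all large $\ell$. The Hecke character $a\mapsto\eta(a/\bar a)$ of $E$ is then trivial on almost all primes of degree one, so $\eta=1$.
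\end{proof}

\section{The Gan--Gross--Prasad Period}\label{periods}

We now combine Section \ref{limits} with local harmonic analysis to prove Theorem \ref{B}.

For $v\notin S$, let $\Omega_v$ and $\Omega_v'$ be the compact spaces of irreducible unitary spherical representations of $G_v$ and $H_v$. Let $\Omega$ and $\Omega'$ be their products. We write $\omega_\pi(g)=\langle\phi,g\phi\rangle$, where $\phi$ is a spherical unit vector of $\pi$.

Let $\zeta$ be a unitary character of $Z(\A^S)$ that is trivial on its intersection with $K$. Let $\mu_v$ be the spherical Plancherel measure of $G_v$ with central character $\zeta_v$, and $\mu_v'$ the spherical Plancherel measure of $H_v$. These are probability measures, characterised as follows. The function $\int\omega_\pi\,d\mu_v$ equals $\overline{\zeta_v(z)}$ on $zK_v$ and vanishes outside $Z_vK_v$. The function $\int\omega_\sigma\,d\mu_v'$ is the indicator function of $K_v'$. Put $\mu=\prod\mu_v$ and $\mu'=\prod\mu_v'$.

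\begin{lemma}\label{plancherel}
Suppose that $\zeta_k\to\zeta$ pointwise. Attach the mass $D_k^{-1}$ to the eigensystem of each member of an eigenbasis of the $\zeta_k$-isotypic part of $M_k$. The resulting measures on $\Omega$ converge weakly, along the ultrafilter, to a finite multiple of $\mu$. The analogous measures for $M_k'$ converge to a multiple of $\mu'$.
\end{lemma}

\begin{proof}
The total masses are bounded. A subgroup of $Z(\A^S)$ of finite index, independent of $k$, acts on $M_k$ by scalars. So the integral of $\omega_\pi(g)$ is a bounded combination of the numbers $D_k^{-1}\overline{\tr\rho_k(\gamma)}$, for a fixed finite set of $\gamma\in Z(\A^S)\,yKgKy^{-1}$. If $g\notin Z(\A^S)K$, no such $\gamma$ is central, and the limit is zero by \eqref{orth}. This characterises the multiples of $\mu$. The argument for $H$ is the same, with $H\cap Z=1$.
\end{proof}

Give $K_v'$ volume one, and put
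$$J_v(\pi,\sigma)=\int_{H_v}\omega_\pi(h)\overline{\omega_\sigma(h)}\,dh .$$

\begin{lemma}\label{local}
On tempered pairs, $J_v$ converges absolutely and uniformly, and it is non-negative. It is positive almost everywhere for $\mu_v\times\mu_v'$.
\end{lemma}

\begin{proof}
For convergence and non-negativity see \cite[Proposition 2.1]{Har} and \cite[Theorem 6.2.1]{SV}. We recall the estimate behind the former. For $a$ in a maximal split torus of $H_v$, let $\delta_G(a)$ be the product of $\max(1,|\alpha(a)|)$ over the weights $\alpha$ in $\operatorname{Lie}G_v$. Define $\delta_H(a)$ likewise. Up to logarithmic factors, the Harish-Chandra functions of $G_v$ and $H_v$ are $O(\delta_G(a)^{-1/2})$ and $O(\delta_H(a)^{-1/2})$, while $\vol(K_v'aK_v')\ll\delta_H(a)$. The ratio $\delta_H/\delta_G$ decays exponentially, since $\operatorname{Lie}G_v/\operatorname{Lie}H_v$ contains the faithful self-dual representation $W\otimes_\Q\Q_v$.

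It follows that $J_v$ is holomorphic for Satake parameters near the unitary ones. By ($\bigstar$), $\mu_v\times\mu_v'$ is absolutely continuous on a coset of a connected compact torus. (At a non-split place $Z_v\subset K_v$. At a split place, $\zeta_v$ prescribes the product of the Satake parameters.) On this coset $J_v$ is real analytic. It is not identically zero, because
$$\iint J_v\,d\mu_v\,d\mu_v'=\vol(K_v\cap K_v')>0 .\qedhere$$
\end{proof}

For $a\in L^2(\mu)$ put $\hat a(g)=\int a(\pi)\omega_\pi(g)\,d\mu(\pi)$, and define $\hat b$ for $b\in L^2(\mu')$ in the same way. Consider the form
$$\beta(a,b)=\int_{H(\A^S)}\hat a(h)\overline{\hat b(h)}\,dh .$$

\begin{proposition}\label{positive}
If $a$ and $b$ are non-negative and non-zero, then $\beta(a,b)>0$.
\end{proposition}

\begin{proof}
By the Plancherel formula, $\|a\|_2^2$ is the sum of $|\hat a|^2$ over the cosets of $Z(\A^S)\prod_{v\notin S}K_v$. Similarly, $\|b\|_2^2$ is the sum of $|\hat b|^2$ over the cosets of $\prod_{v\notin S}K_v'$. The groups $H_v\cap Z_vK_v$ are compact, and they equal $K_v'$ for almost all $v$. So $\beta$ is bounded.

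Let $S_1$ be a finite set of primes, disjoint from $S$, such that $H_v\cap Z_vK_v=K_v'$ outside $S\cup S_1$. Let $\beta_1$ be the analogue of $\beta$ for the primes outside $S\cup S_1$. It has norm at most one. A function of mean zero has a transform that vanishes on the trivial coset, while a constant has a transform supported there. Hence
\begin{equation}\label{tail}
\Bigl|\beta_1(a',b')-\int a'\int\overline{b'}\Bigr|\leq\Bigl\|a'-\int a'\Bigr\|_2\,\Bigl\|b'-\int b'\Bigr\|_2 .
\end{equation}
Moreover, $\beta_1$ is non-negative on non-negative functions. For functions of finitely many coordinates this follows from Lemma \ref{local}, and in general by taking conditional expectations.

Let $a_\pi$ and $b_\sigma$ be the functions obtained from $a$ and $b$ by fixing their coordinates $\pi$ and $\sigma$ in $S_1$. Then
\begin{equation}\label{disint}
\beta(a,b)=\iint\prod_{v\in S_1}J_v(\pi_v,\sigma_v)\cdot\beta_1(a_\pi,b_\sigma)\,d\pi\,d\sigma ,
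\end{equation}
with respect to the Plancherel measures at $S_1$. Indeed, both sides are continuous in $(a,b)$, and they agree on pure tensors by Fubini's theorem.

As $S_1$ grows, the conditional expectations $\pi\mapsto\int a_\pi$ converge to $a\neq0$ in $L^2$. So for large $S_1$ we have $\|a_\pi-\int a_\pi\|_2<\int a_\pi$ on a set of $\pi$ of positive measure. The same holds for $b$. On the product of these two sets, \eqref{tail} gives $\beta_1(a_\pi,b_\sigma)>0$. The result follows from \eqref{disint} and Lemma \ref{local}.
\end{proof}

\begin{theorem}\label{product}
Let $\delta>0$ and let $k$ be large in terms of $\delta$. Suppose that $\cA\subset M_k$ is $\T$-stable, $\cB\subset M_k'$ is $\T'$-stable, and both have dimension at least $\delta k^n$. Then $\cP$ is not identically zero on $\cA\times\cB$.
\end{theorem}

\begin{proof}
Suppose that $(\cA_k,\cB_k)$ are counterexamples with $k\to\infty$. Only boundedly many characters of $Z(\A^S)$ occur in $M_k$. After decreasing $\delta$, we may therefore assume that this group acts on $\cA_k$ by a character $\zeta_k$. Put $\zeta=\lim\zeta_k$.

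Define $P$ and $f$ from $\cA_k$ as in Section \ref{limits}, and define $Q$ and $f'$ from $\cB_k$ in the same way. Summing over orthonormal bases, we have
$$0=\lim_kD_k^{-1}\sum_{\phi,\phi'}|\cP(\phi,\phi')|^2=\int_{[H]}\int_{[H]}\langle P(h_1,h_2),Q(h_1,h_2)\rangle\,dh_1\,dh_2 .$$
The integrals here are finite sums.

The centre of $H(\A^S)$ acts through $\T'$, and it separates the weights $j$. Indeed, it contains the image of an element of infinite order in the centre of $H(\Q)$ that lies in $K_v'$ for all $v\in S$. So $\cB_k$ has an orthonormal basis of forms with values in single summands $\cS_j(W)$. These summands are the eigenspaces of $\Op_k(z_e)$. Hence $Q(h_1,h_2)$ commutes with $\Op(z_e)$ and is supported on $\Delta_H$.

By Propositions \ref{support} and \ref{radial}, the integrand equals
$$\sum_{\gamma\in H(\Q)}f(h_1^{-1}\gamma h_2)\,\overline{\tau(Q(h_1,\gamma h_2))},$$
and the sum converges absolutely by Bessel's inequality. Unfolding gives $\int_{H(\A_f)}f\overline{f'}=0$. By Lemma \ref{test}(iii), $f(h)=0$ unless $h_v\in K_v'$ for all $v\in S$. Under these groups $f$ and $f'$ transform by the same character. Therefore
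$$\int_{H(\A^S)}f(h)\overline{f'(h)}\,dh=0 .$$

By Lemma \ref{plancherel}, the measures attached to $\cA_k$ and $\cB_k$ converge to $a\mu$ and $b\mu'$, for bounded functions $a,b\geq0$. These functions are non-zero by the assumption on the dimensions. Away from $S$ we have $f=\hat a$ and $f'=\hat b$. Thus $\beta(a,b)=0$, which contradicts Proposition \ref{positive}.
\end{proof}

\section{The Central \texorpdfstring{$L$}{L}-values}

We first justify the sizes of the two families, and then prove Theorem \ref{A}.

\begin{lemma}
We have $\#\cF_k\asymp k^n$ and $\#\cG_{\leq X}\asymp X^n$ for large $k$ and $X$.
\end{lemma}

\begin{proof}
The upper bounds follow from Lemma \ref{test}(i). For the lower bounds we may take $\fc=1$. Then Lemma \ref{test}(ii) gives $\#\cF_k=\dim M_k=\#Y\cdot D_k$.

By \eqref{orth}, the invariants of a finite subgroup of $H(\Q)$ in $\cS_X(V)$ have dimension $\gg D_X$. So there are $\gg X^n$ everywhere spherical $\sigma$ with $j\leq X$. If the parameter of $\sigma$ is not generic, then two of its Satake parameters at a fixed split prime $\ell\notin S$ have ratio $\ell$. This is a closed condition of Plancherel measure zero. Lemma \ref{plancherel} holds with the same proof when $\chi$ is replaced by the trivial character, and it shows that there are $o(X^n)$ such $\sigma$.
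\end{proof}

\begin{theorem}\label{final}
There is a subset $\cG^{\mathrm{exc}}\subset\cG$ of density zero such that, for every $\sigma\in\cG\setminus\cG^{\mathrm{exc}}$,
$$\frac{\#\{\pi\in\cF_k:L(1/2,\pi\times\sigma^\vee)\neq0\}}{\#\cF_k}=1+O_\sigma\Bigl(\frac1k\Bigr).$$
\end{theorem}

\begin{proof}
Let $\cG^{(i)}$ be the set of $\sigma$ that satisfy alternative (A) of Theorem \ref{zeroone} with the index $i$. Let $\cG^{\mathrm{exc}}$ be the union of these finitely many sets.

Suppose that $\#(\cG^{(i)}\cap\cG_{\leq X})\geq\delta X^n$ for some $\delta>0$ and arbitrarily large $X$. Choose $k$ in the progression attached to $i$, with $X\leq k\leq X+O(1)$. Put
$$\cA=\cA_k^{(i)},\qquad\cB=\bigoplus_{\sigma\in\cG^{(i)}\cap\cG_{\leq X}}M'[\sigma]\subset M_k' .$$
Both spaces are Hecke-stable of dimension $\gg k^n$, and $\cP$ vanishes on $\cA\times\cB$. This contradicts Theorem \ref{product}. So $\cG^{\mathrm{exc}}$ has density zero.

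Now let $\sigma\notin\cG^{\mathrm{exc}}$, so that alternative (B) holds. Each $\pi\in\cF_k$ contributes a non-zero subspace to some eigenspace $\cE$. By Proposition \ref{classical}(ii), boundedly many $\pi$ contribute to the same $\cE$. Hence, for all but $O_\sigma(k^{n-1})$ of the $\pi$, the period is non-zero on $\cE\times M'[\sigma]$.

For such a $\pi$, some representation $\pi'$ contributing to $\cE$ has a non-zero period against $\sigma$. It has the same Hecke eigenvalues as $\pi$, and therefore the same base change. Theorem \ref{ggp} gives
$$L(1/2,\pi\times\sigma^\vee)=L(1/2,\pi'\times\sigma^\vee)\neq0 .\qedhere$$
\end{proof}

\begin{thebibliography}{BDGJW}
\small
\bibitem[Bar91]{Bar} W. Bartenwerfer, Die Beschr\"anktheit der St\"uckzahl der Fasern $K$-analytischer Abbildungen, \emph{J. reine angew. Math.} 416 (1991).
\bibitem[BDGJW]{BDGJW} D. Barrera Salazar, M. Dimitrov, A. Graham, A. Jorza and C. Williams, On the $\GL(2n)$ eigenvariety: branching laws, Shalika families and $p$-adic $L$-functions, arXiv preprint (2022).
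\bibitem[BL03]{BL} J. Bourgain and E. Lindenstrauss, Entropy of quantum limits, \emph{Comm. Math. Phys.} 233 (2003).
\bibitem[BLL16]{BLL} S. Brooks, E. Le Masson and E. Lindenstrauss, Quantum ergodicity and averaging operators on the sphere, \emph{IMRN} (2016).
\bibitem[BPCZ22]{BPCZ} R. Beuzart-Plessis, P.-H. Chaudouard and M. Zydor, The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case, \emph{Publ. Math. IH\'ES} 135 (2022).
\bibitem[COU01]{COU} L. Clozel, H. Oh and E. Ullmo, Hecke operators and equidistribution of Hecke points, \emph{Invent. Math.} 144 (2001).
\bibitem[CV07]{CV} C. Cornut and V. Vatsal, Nontriviality of Rankin--Selberg $L$-functions and CM points, in \emph{$L$-functions and Galois representations}, Cambridge Univ. Press, 2007.
\bibitem[Dim23]{Dim} X. Dimitrakopoulou, Anticyclotomic $p$-adic $L$-functions for Coleman families of $U_{n+1}\times U_n$, arXiv preprint (2023).
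\bibitem[GS]{GS} M. Greenberg and M. A. Seveso, Triple product $p$-adic $L$-functions for balanced weights, arXiv:1506.05681.
\bibitem[Har14]{Har} R. N. Harris, The refined Gross--Prasad conjecture for unitary groups, \emph{IMRN} (2014).
\bibitem[IS00]{IS} H. Iwaniec and P. Sarnak, The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros, \emph{Israel J. Math.} 120 (2000).
\bibitem[Jan]{Jan} F. Januszewski, Non-abelian $p$-adic Rankin--Selberg $L$-functions and non-vanishing of central $L$-values, arXiv:1708.02616.
\bibitem[Jin26]{Jin} S. Jin, Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists, arXiv:2612.28377.
\bibitem[JN]{JN} S. Jana and R. Nunes, Moments of $L$-functions via a relative trace formula, arXiv:2309.06461.
\bibitem[JPSS81]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, Conducteur des repr\'esentations du groupe lin\'eaire, \emph{Math. Ann.} 256 (1981).
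\bibitem[KMSW]{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin and P.-J. White, Endoscopic classification of representations: inner forms of unitary groups, arXiv:1409.3731.
\bibitem[KS99]{KS} N. Katz and P. Sarnak, Zeroes of zeta functions and symmetry, \emph{Bull. Amer. Math. Soc.} 36 (1999).
\bibitem[Lab11]{Lab} J.-P. Labesse, Changement de base CM et s\'eries discr\`etes, in \emph{On the stabilization of the trace formula}, International Press, 2011.
\bibitem[Lip88]{Lip} L. Lipshitz, Isolated points on fibers of affinoid varieties, \emph{J. reine angew. Math.} 384 (1988).
\bibitem[Mac71]{Mac} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Ramanujan Institute, Madras, 1971.
\bibitem[MM59]{MM} M. Marcus and B. N. Moyls, Transformations on tensor product spaces, \emph{Pacific J. Math.} 9 (1959).
\bibitem[Mok15]{Mok} C. P. Mok, Endoscopic classification of representations of quasi-split unitary groups, \emph{Mem. Amer. Math. Soc.} 235 (2015).
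\bibitem[MRY]{MRY} P. Michel, D. Ramakrishnan and L. Yang, Bessel periods on $U(2,1)\times U(1,1)$, relative trace formula and non-vanishing of central $L$-values, arXiv:2309.08490.
\bibitem[NV21]{NV} P. Nelson and A. Venkatesh, The orbit method and analysis of automorphic forms, \emph{Acta Math.} 226 (2021).
\bibitem[Oh02]{Oh} H. Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, \emph{Duke Math. J.} 113 (2002).
\bibitem[Par06]{Par} J. Parkinson, Spherical harmonic analysis on affine buildings, \emph{Math. Z.} 253 (2006).
\bibitem[Pyt81]{Pyt} T. Pytlik, Radial functions on free groups and a decomposition of the regular representation into irreducible components, \emph{J. reine angew. Math.} 326 (1981).
\bibitem[Roc98]{Roc} A. Roche, Types and Hecke algebras for principal series representations of split reductive $p$-adic groups, \emph{Ann. Sci. \'ENS} 31 (1998).
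\bibitem[Rod75]{Rod} F. Rodier, Mod\`ele de Whittaker et caract\`eres de repr\'esentations, in \emph{Lecture Notes in Math.} 466, Springer, 1975.
\bibitem[Roh84]{Roh} D. Rohrlich, On $L$-functions of elliptic curves and cyclotomic towers, \emph{Invent. Math.} 75 (1984).
\bibitem[SST16]{SST} P. Sarnak, S. W. Shin and N. Templier, Families of $L$-functions and their symmetry, in \emph{Families of automorphic forms and the trace formula}, Springer, 2016.
\bibitem[SV17]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem[Whi]{Whi} P.-J. White, Tempered automorphic representations of the unitary group, arXiv:1106.1127.
\bibitem[WXZ17]{WXZ} D. Wan, L. Xiao and J. Zhang, Slopes of eigencurves over boundary disks, \emph{Math. Ann.} 369 (2017).
\bibitem[Yan]{Yan} L. Yang, Relative trace formula, subconvexity and quantitative nonvanishing of Rankin--Selberg $L$-functions for $\GL(n+1)\times\GL(n)$, arXiv:2309.07534.
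\bibitem[Zha14]{Zha} W. Zhang, Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups, \emph{Ann. of Math.} 180 (2014).
\end{thebibliography}

\end{document}
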